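# A short unconditional proof of the Gunther–Morrow theorem on low-degree points of hyperelliptic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gunther and Morrow proved, under a transversality assumption, that for $1<d<g$ a positive proportion of genus $g$ hyperelliptic curves over $\mathbb Q$ with a rational Weierstrass point have at most $B_d$ unexpected points of degree $d$, with $B_2=24$ and $B_3=114$. We give a short proof that needs no assumption, treats all $d<g$ at once, and gives $B_d=0$.

## 1. Introduction

Let $M$ be the variety of tuples $a=(a_2,\dots,a_{2g+1})$ for which the right side of
$$C_a:\quad y^2=x^{2g+1}+a_2x^{2g-1}+\dots+a_{2g+1}$$
is separable. Call $a$ *minimal at $p$* if it is $p$-integral and $p^{2i}\nmid a_i$ for some $i$. Every genus $g$ hyperelliptic curve over $\mathbb Q$ with a marked rational Weierstrass point $\infty$ has a unique such equation that is minimal at all primes. We order these curves by the height $\max|a_i|^{1/i}$. "Positive proportion" means positive lower density.

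An algebraic point $P\ne\infty$ of degree $d$ is *expected* if $x(P)$ has degree $d/2$, and *unexpected* otherwise. In particular it is unexpected whenever $d$ is odd.

**Known results.** The main theorem of Gunther and Morrow [GM, Theorem 1.6] is conditional on an unproved hypothesis about tropical intersections [GM, Assumption 5.7]. It says that for every $d>1$ there is a constant $B_d$ such that, for every $g>d$, a positive proportion of the curves have at most $B_d$ unexpected points of degree $d$. It also says that one may take $B_2=24$ and $B_3=114$.

Unconditionally, Poonen and Stoll [PS] obtained the bound $0$ for $d=1$ and $g\ge3$. Laga and Swaminathan [LS] obtained it for $d=2$ and $g\ge4$. I know of no earlier unconditional proof for $(d,g)=(2,3)$ or for any $d\ge3$.

**The new result.** Let $J_a$ be the Jacobian of $C_a$, and let
$$\Theta_a=\{[D-(g-1)\infty]: D\ge0,\ \deg D=g-1\}\subset J_a$$
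be its theta divisor.

**Theorem 1.** *For every $g\ge3$, a positive proportion of the curves $C_a$ satisfy $\Theta_a(\mathbb Q)=\{0\}$. These curves have no unexpected points of any degree $d<g$.*

Since $1<d<g$ forces $g\geq 3$, this proves all parts of the theorem of [GM], without its assumption and with $B_d=0$.

**The method.** Following Poonen and Stoll, write a nonzero point of $\Theta(\mathbb Q)$ as $2^jQ$, where $Q$ gives a nonzero 2-Selmer element. By Bhargava and Gross, there are on average at most two nonzero Selmer elements, and they are locally equidistributed. So it suffices to confine $Q$ to fewer than half of the local classes.

The new step is to treat large and small $j$ at different primes.

- For large $j$, the point $2^jQ$ is 2-adically close to $0$. Only the tangent cone of $\Theta$ matters there, and it is given by one Hankel determinant.
- For bounded $j$, we use odd primes at which the curve has $g$ conjugate nodes. A rational effective divisor of degree less than $g$ cannot meet these nodes. This gives a parity condition on $Q$ at each such prime.

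Thus we never count zeros of $p$-adic integrals. The proof in [GM] uses Faltings's theorem on subvarieties of abelian varieties, simplicity of most Jacobians, Stoll's vanishing bound, rigid and tropical intersection theory, and separate case analyses for $d=2,3$. None of these is needed here, nor is the disc-by-disc computation of [LS]. As in [PS] and [LS], we use the Bhargava–Gross theorem in its equidistribution form, where [GM] uses its consequence for ranks.

From now on $g\ge3$. For a subset $\Sigma$ of a finite group, $\mu(\Sigma)$ denotes the proportion of the group that it occupies.

## 2. Background

### Nearby curves

Any curve $y^2=f(x)$ over $\mathbb Q_p$, with $f$ monic and separable of degree $2g+1$, becomes some $C_a$ with $a$ minimal at $p$ after translating and scaling. Minimality at $p$ is an open condition.

Let $\mathcal J\to M$ be the relative Jacobian. The $\Theta_a$ are the fibres of a relative Cartier divisor on $\mathcal J$. The map $\mathcal J(\mathbb Q_p)\to M(\mathbb Q_p)$ is a proper submersion of $p$-adic manifolds. In particular, if $b_n\to a$, then any sequence $Q_n\in J_{b_n}(\mathbb Q_p)$ has a subsequence converging to a point of $J_a(\mathbb Q_p)$. Multiplication by $2^t$ is finite étale, so its image $2^t\mathcal J(\mathbb Q_p)$ is open and closed.

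Fix $a\in M(\mathbb Q_p)$ and put $\Gamma_p=J_a(\mathbb Q_p)/2J_a(\mathbb Q_p)$. Translate $2\mathcal J(\mathbb Q_p)$ by local sections through representatives of $\Gamma_p$. The resulting open and closed sets partition the fibre over $a$, and hence, by properness, all nearby fibres. This identifies $J_b(\mathbb Q_p)/2J_b(\mathbb Q_p)$ with $\Gamma_p$ for $b$ near $a$. The class $\overline Q\in\Gamma_p$ is then a locally constant function of $(b,Q)$.

### Selmer elements

We need only the upper bound in the equidistribution theorem.

**Theorem 2** (Bhargava–Gross [BG, §12]). *Let $S$ be a finite set of primes. For each $p\in S$, fix a minimal point of $M(\mathbb Q_p)$, with group $\Gamma_p$, and a sufficiently small compact open neighbourhood $U_p$ of it. Let $\mathcal F$ be the family of curves over $\mathbb Q$ whose minimal equation lies in every $U_p$. Then $\mathcal F$ has positive density. For every $\Sigma\subset\prod_{p\in S}\Gamma_p$, the average over $\mathcal F$ of the number of nonzero 2-Selmer elements with image in $\Sigma$ has limit superior at most $2\mu(\Sigma)$.*

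Theorem 12.4 of [BG] is worded for one place. The version for several primes comes from the same count, as follows. Bhargava and Gross identify nonzero Selmer elements with the irreducible, locally soluble rational orbits in a representation of $\mathrm{SO}_{2g+1}$. The image of an element in $\Gamma_p$ corresponds to its orbit over $\mathbb Q_p$. They count integral orbits with a product of $p$-adic weights, each locally constant where the discriminant is nonzero. This bounds the average by a product over all places, whose value is $2$. The weight at $p$ enters only through the factor
$$\int_{U_p}\ \sum_{\sigma\in J_b(\mathbb Q_p)/2J_b(\mathbb Q_p)}\frac{db}{\#J_b(\mathbb Q_p)[2]}$$
(see [BG, Theorem 12.2 and the proof of Theorem 12.4]). Prescribing the image $\gamma_p\in\Gamma_p$ multiplies the weight at $p$ by a locally constant indicator function, and keeps only the term $\sigma=\gamma_p$. This divides the factor at $p$ by $\#\Gamma_p$ and changes no other factor. Do this for each $p\in S$, and sum over $(\gamma_p)\in\Sigma$.

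### The tangent cone

On a curve $y^2=f(x)$ with $\deg f=2g+1$, the differentials $\omega_i=x^i\,dx/2y$, for $0\le i<g$, give coordinates $v_i$ on the tangent space of the Jacobian. Put
$$m=\lfloor (g-1)/2\rfloor\ge1,\qquad H(v)=\det(v_{i+j})_{0\le i,j\le m}.$$

The Riemann–Kempf singularity theorem [ACGH, Chapter VI, §2] describes the theta divisor in $\mathrm{Pic}^{g-1}$ near a line bundle $L$ lying on it. If $(s_i)$ and $(t_j)$ are bases of $H^0(L)$ and $H^0(\Omega^1\otimes L^{-1})$, then the lowest-degree part of a local equation is a nonzero multiple of $\det(s_it_j)$.

For $L=\mathcal O((g-1)\infty)$ we may take $s_i=x^i$ and $t_j=\omega_j$ for $0\le i,j\le m$. Hence a local equation of $\Theta$ at $0$ has the form
$$cH(v)+(\text{terms of degree}>m+1),\qquad c\ne0. \tag{1}$$

## 3. Small powers of 2: the odd primes

**Proposition 3.** *Let $p$ be an odd prime and $k\ge1$. There are a minimal $a\in M(\mathbb Q_p)$ and a set $\Sigma_p\subset\Gamma_p$ with $\mu(\Sigma_p)=1/2$ such that the following holds for all $b$ near $a$. If $Q\in J_b(\mathbb Q_p)$ and $2^jQ\in\Theta_b$ for some $0\le j<k$, then $\overline Q\in\Sigma_p$.*

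*Proof.* Let $\alpha$ be the square of a generator of $\mathbb F_{p^g}^\times$. Its order $(p^g-1)/2$ exceeds the size of every proper subfield, so $\alpha$ has degree $g$ over $\mathbb F_p$. Lift its minimal polynomial to a monic $h\in\mathbb Z_p[x]$. Put $N=2^k$ and consider
$$C:\quad y^2=xh(x)^2+p^N.$$
The special fibre is geometrically integral. Its singular points are $g$ nodes, namely $(\alpha,0)$ and its conjugates.

Let $K/\mathbb Q_p$ be unramified of degree $g$, with ring of integers $\mathcal O$. Since $\alpha$ is a nonzero square, the completed local ring over $\mathcal O$ at $(\alpha,0)$ is
$$\mathcal O[[s,t]]/(st-p^N),\qquad s,t=y\pm h(x)\sqrt x .$$
The same holds at the conjugate nodes. In particular the generic fibre $C$ is smooth. Let $J$ be its Jacobian.

In the minimal resolution over $\mathcal O$, the node $(\alpha,0)$ is replaced by a chain $E_1,\dots,E_{N-1}$ of curves of self-intersection $-2$. Points with $v_p(s)=i$ specialize to $E_i$. The two ends of the chain meet the strict transform $E_0$ of the special fibre. The divisor $Z=\sum_{i=1}^{N-1}iE_i$ satisfies
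$$Z\cdot E_0=N,\qquad Z\cdot E_{N-1}=-N,$$
and has intersection number $0$ with every other component.

The closure of a principal divisor on $C_K$ differs from a principal divisor on the resolution by a vertical divisor. Therefore
$$\chi([D])=(\text{closure of }D)\cdot Z\pmod N$$
defines a homomorphism $\chi:J(\mathbb Q_p)\to\mathbb Z/N$.

*The map $\chi$ is onto.* The $K$-point $(s,t)=(p,p^{N-1})$ meets $E_1$, and its other $g-1$ conjugates reduce to the other nodes. If $D$ is the sum of these $g$ points, then $\chi([D-g\infty])=1$.

*The map $\chi$ vanishes on $\Theta(\mathbb Q_p)$.* Since $C$ has a rational point, every element of $\Theta(\mathbb Q_p)$ is $[D-(g-1)\infty]$ with $D$ effective and defined over $\mathbb Q_p$. The points of $D$ reduce to a Galois-stable set with fewer than $g$ elements. This set contains no node, so the closure of $D$ misses $Z$. So does the closure of $\infty$.

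Consequently, if $2^jQ\in\Theta$ with $j<k$, then $\chi(Q)$ is even. Choose a minimal $a$ with $C_a\cong C$, and let $\Sigma_p\subset\Gamma_p$ be the kernel of $\chi$ modulo $2$. This proves the assertion for $b=a$.

Suppose there were counterexamples $Q_n$ over parameters $b_n\to a$. Along a subsequence, $j$ would be constant and $Q_n$ would converge. The relative theta divisor is closed and the class in $\Gamma_p$ is locally constant, so the limit would be a counterexample over $a$. ∎

## 4. Large powers of 2: the prime 2

Choose a monic $F\in\mathbb Z_2[x]$ of degree $2g+1$ with
$$F\equiv x^{2g+1}+2\pmod4$$
whose non-leading coefficients are algebraically independent over $\mathbb Q$. This is possible because every residue class in $\mathbb Z_2$ is uncountable. In this section $C$ is the curve
$$y^2+xy=F(x),\qquad\text{equivalently}\qquad Y^2=f(x),$$
where $Y=y+x/2$ and $f=F+x^2/4$. The $2g+1$ roots of $f$ are algebraically independent.

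Let $J$ be the Jacobian of $C$ and $\Theta$ its theta divisor. The forms $\omega_i=x^i\,dx/(2y+x)$ define the logarithm homomorphism
$$\log:J(\mathbb Q_2)\to\mathbb Q_2^g,\qquad P\mapsto\Big(\int_0^P\omega_i\Big)_{0\le i<g}.$$

The first lemma is an analogue for $\Theta$ of the result in [PS] on torsion points of the generic curve. Its proof imitates the Wronskian proof of the Mason–Stothers theorem.

**Lemma 4.** *The divisor $\Theta$ contains no point of odd order $n>1$.*

*Proof.* Let $K$ be the algebraic closure of the field generated by the roots of $f$. Such a point would be defined over $K$. Write it as $[D-d\infty]$, with $D$ an effective divisor of degree $d<g$ on the affine curve. Then $n(D-d\infty)=\operatorname{div}(A+BY)$ for some $A,B\in K[x]$. Neither $A$ nor $B$ is zero: otherwise the hyperelliptic involution would fix $D$, and the point would equal its negative.

Divide $A$ and $B$ by their greatest common divisor. Then $R=A^2-fB^2$ is coprime to $B$ and has at most $g-1$ distinct roots. So $G=\gcd(R,dR/dx)$ has degree at least $\deg R-g+1$. Also
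$$\deg R=\max(2\deg A,\ 2\deg B+2g+1)\ge\deg A+\deg B+g+1.$$

Let a derivation $\partial$ of $K$ act on $K(x)$ with $\partial x=0$, and put
$$W_\partial=AB\,\partial f+2f(A\,\partial B-B\,\partial A).$$
Then $\deg W_\partial\le\deg A+\deg B+2g+1\le\deg R+g$, and
$$BW_\partial=A^3\,\partial(fB^2/A^2)=2R\,\partial A-A\,\partial R.$$
Since $G$ divides both $R$ and $\partial R$ and is coprime to $B$, the quotient $W_\partial/G$ is a polynomial. Its degree is at most $2g-1$.

Such polynomials form a $K$-vector space of dimension $2g$, while the derivations of $K$ form one of dimension $2g+1$. Hence $W_\partial=0$ for some $\partial\ne0$. Write $fB^2/A^2=c\prod_e(x-e)^{n_e}$. Then
$$0=\frac{\partial c}{c}-\sum_e\frac{n_e\,\partial e}{x-e}.$$
At each root $e$ of $f$ the exponent $n_e$ is odd, so $\partial e=0$. These roots form a transcendence basis of $K$. Thus $\partial=0$, a contradiction. ∎

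Put $\Lambda=\{(w_0,\dots,w_{g-1})\in\mathbb Z_2^g: w_0\text{ is even}\}$.

**Lemma 5.** $\log J(\mathbb Q_2)=2\Lambda$.

*Proof.* The special fibre $y^2+xy=x^{2g+1}$ of the Weierstrass model $\mathcal C$ is geometrically integral. Its only singularity is a node at $(0,0)$, where $\mathcal C$ is regular because $F(0)\equiv2\pmod 4$. So the Néron model of $J$ is $\mathrm{Pic}^0_{\mathcal C/\mathbb Z_2}$ [BLR, Theorem 9.5/1]. Its invariant differentials have basis $\omega_0,\dots,\omega_{g-1}$.

The special fibre of this group scheme is an extension by $\mathbb G_m$ of the Jacobian of the normalization $z^2+z=x^{2g-1}$. That curve is an Artin–Schreier cover of the line with one branch point, so it has 2-rank zero. Hence the kernel of reduction has odd index in $J(\mathbb Q_2)$. It suffices to show that this kernel has logarithm $2\Lambda$.

Choose coordinates $z_0,\dots,z_{g-1}$ on the formal group with $\omega_i=dz_i$ at the origin. The kernel of reduction consists of the points $z=2u$ with $u\in\mathbb Z_2^g$. Let $\beta_{ij}$ be the coefficient of $z_j\,dz_j$ in $\omega_i$.

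The series $\int\omega_i$ has integral partial derivatives. So its coefficients in degree $n$ lie in $\frac1n\mathbb Z_2$, and its mixed quadratic coefficients are integral. As $2^n/n\in4\mathbb Z_2$ for $n\ge3$, we get
$$\tfrac12\log_i(2u)\equiv u_i+\sum_j\beta_{ij}u_j^2\pmod2.$$

In characteristic 2, the Cartier operator sends a closed form $\sum A_j\,dz_j$ to $\sum(\partial A_j/\partial z_j)^{1/2}dz_j$, and it preserves invariant forms. Evaluating at the origin shows that it sends $\omega_i$ to $\sum_j\beta_{ij}\omega_j$ modulo 2.

The Cartier operator commutes with pullback, so we may also compute it on the smooth part of the reduced curve. There $\omega_i=x^i\,dx/x$, which is sent to $\omega_{i/2}$ for even $i$ and to $0$ for odd $i$. Therefore
$$\tfrac12\log_i(2u)\equiv\begin{cases}u_i+u_{i/2}&\text{if } i\text{ is even},\\ u_i&\text{if } i\text{ is odd}\end{cases}\pmod 2.$$
The coordinate $i=0$ is always even, and the remaining coordinates take all possible values modulo 2. Finally, the formal logarithm maps $(4\mathbb Z_2)^g$ onto itself. So the image is exactly $2\Lambda$. ∎

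**Lemma 6.** *Fewer than half of the $2^g$ classes in $\Lambda/2\Lambda$ contain a zero of $H$.*

*Proof.* We first show that $H(w)=1$ for exactly half of the vectors $w\in\mathbb F_2^g$ with $w_0=0$. This is a special case of a count of Dwivedi and Grinberg [DG]. Here is a direct proof.

Define a linear form on polynomials of degree at most $2m$ by $\lambda(x^i)=w_i$. Put $\Delta_r=\det(w_{i+j})_{0\le i,j<r}$, so that $\Delta_0=1$ and $\Delta_{m+1}=H$. If $r\le m$ and $\Delta_r=1$, there is a unique monic $q$ of degree $r$ with $\lambda(x^iq)=0$ for all $i<r$. If this vanishing holds for all $i<s$, where $r\le s\le m$, then
$$\Delta_{s+1}=\lambda(x^sq). \tag{2}$$
To see this, replace the rows indexed by $x^r,\dots,x^s$ with the rows indexed by $q,xq,\dots,x^{s-r}q$. The matrix becomes block triangular. One block has determinant $\Delta_r=1$, and the other is anti-triangular with $\lambda(x^sq)$ along its antidiagonal.

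By (2), $r$ is the largest index at most $m$ with $\Delta_r=1$ exactly when $\Delta_r=1$ and $\lambda(x^iq)=0$ for all $i<m$. This condition and $q$ depend only on the $w_i$ with $i<m+r$. For this largest $r$, changing $w_{m+r}$ therefore preserves $r$ and $q$, and it changes $H=\lambda(x^mq)$. This involution fixes $w_0$ because $m\ge1$, which proves the count.

So $H$ is odd on half of the classes of $\Lambda/2\Lambda$. We need one more class without zeros. Take the class on which $w_0\equiv2\pmod4$, $w_{m+1}$ is odd, and all other $w_i$ are even. The first row and column of $(w_{i+j})$ are even, and the complementary block is an antidiagonal permutation matrix modulo 2. Hence $H(w)\equiv2\pmod4$ throughout this class. ∎

Choose a minimal $a\in M(\mathbb Q_2)$ with $C_a\cong C$. By Lemma 5, $\frac12\log$ induces a surjective homomorphism $\Gamma_2\to\Lambda/2\Lambda$. Let $\Sigma_2\subset\Gamma_2$ be the preimage of the classes that contain a zero of $H$. By Lemma 6,
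$$\mu(\Sigma_2)\le\tfrac12-2^{-g}. \tag{3}$$

**Proposition 7.** *There is $k\ge1$ such that the following holds for all $b$ near $a$. If $Q\in J_b(\mathbb Q_2)$ and $0\ne2^jQ\in\Theta_b$ for some $j\ge k$, then $Q$ has infinite order and $\overline Q\in\Sigma_2$.*

*Proof.* Otherwise there are counterexamples $P_n=2^{j_n}Q_n$ over parameters $b_n\to a$, with $j_n\to\infty$. Pass to a subsequence with $Q_n\to Q$ and $P_n\to P\in\Theta(\mathbb Q_2)$.

Each $2^t\mathcal J(\mathbb Q_2)$ is closed, so $P$ is divisible by every power of 2 in $J(\mathbb Q_2)$. This group is the product of $\mathbb Z_2^g$ and a finite group, so $P$ has odd order. By Lemma 4, $P=0$.

Extend the basis $(\omega_i)$ analytically to nearby curves. Then $b$ and $v=\log$ form an analytic chart of $\mathcal J(\mathbb Q_2)$ near $(a,0)$. For large $n$ the nonzero point $P_n$ lies in this chart. So $\log P_n\ne0$, and $Q_n$ has infinite order. Moreover $\log Q_n\to\log Q$, as one sees after multiplying by a positive integer that takes $Q$ into the chart.

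Let $\theta(b,v)$ be a local equation for the relative theta divisor. By (1), it has no terms of degree at most $m$ in $v$, and at $b=a$ its part of degree $m+1$ is $cH(v)$ with $c\ne0$. Therefore
$$0=2^{-(m+1)j_n}\,\theta\big(b_n,\,2^{j_n}\log Q_n\big)\ \longrightarrow\ cH(\log Q).$$
Thus $\overline Q\in\Sigma_2$. For large $n$ we have $\overline{Q_n}=\overline Q$, so $Q_n$ is not a counterexample after all. ∎

## 5. Proof of Theorem 1

Take $k$ from Proposition 7. Choose a set $T$ of $g+1$ odd primes, and apply Proposition 3 with this $k$ at each of them. Put $S=T\cup\{2\}$. Let $\mathcal F$ be the family of Theorem 2 defined by neighbourhoods of the chosen local curves, small enough that both propositions apply. Define
$$\Sigma=\Big\{(\gamma_p)\in\prod_{p\in S}\Gamma_p:\ \gamma_2\in\Sigma_2,\ \text{ or }\ \gamma_p\in\Sigma_p\text{ for all }p\in T\Big\}.$$
By (3),
$$2\mu(\Sigma)\le2\big(\tfrac12-2^{-g}+2^{-g-1}\big)=1-2^{-g}.$$
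By Theorem 2, the curves having no nonzero Selmer element with image in $\Sigma$ have lower density at least $2^{-g}$ in $\mathcal F$. They therefore form a positive proportion of all curves.

Take such a curve, with Jacobian $J$, and suppose $0\ne P\in\Theta(\mathbb Q)$. If $P$ were divisible by every power of 2 in the finitely generated group $J(\mathbb Q)$, it would be torsion. It would then be $2^k$ times a torsion point, contrary to Proposition 7. So we can write
$$P=2^jQ,\qquad Q\in J(\mathbb Q)\setminus2J(\mathbb Q),$$
and $Q$ defines a nonzero Selmer element. Its image lies in $\Sigma$, by Proposition 7 if $j\ge k$ and by Proposition 3 if $j<k$. This is a contradiction, so $\Theta(\mathbb Q)=\{0\}$.

Finally, take a point other than $\infty$ of degree $d<g$ on this curve, and let $D$ be the sum of its conjugates. Then $[D-d\infty]\in\Theta(\mathbb Q)=\{0\}$. So $D-d\infty$ is the divisor of a function $u\in\mathbb Q[x,y]$. The functions $x$ and $y$ have poles of orders $2$ and $2g+1>d$ at $\infty$. Hence $d$ is even and $u$ is a polynomial in $x$ of degree $d/2$. The $x$-coordinate of our point is a root of $u$, so it has degree at most $d/2$. Its degree is exactly $d/2$ because $x$ is a map of degree 2. Thus the point is expected. ∎
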